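\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pr}[theo]{Property}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ia}{\mathcal I}
\newcommand{\Ja}{\mathcal J}
\newcommand{\Sa}{\mathcal S}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Da}{\mathcal D}
\newcommand{\Va}{\mathcal V}
\newcommand{\rb}{\bar\rho}
\newcommand{\rh}{\hat\rho_R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Div}{div}

\title{Large deviations for the ground state of the Bose gas\\
and hydrodynamics in imaginary time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

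\noindent{\bf Abstract:} We study the ground state of a Bose gas with
repulsive short range interaction in the thermodynamic limit, in any
dimension $d$, assuming neither low density nor weak coupling. We prove that
its density at scale $R$ satisfies a large deviation principle with speed
$R^{d+1}$. The rate function is the minimum of a convex action, whose
minimizers solve the Euler equation with the sign of the pressure reversed. We
deduce the exact exponential rate of the probability that a large convex
region is empty. This proves Abanov's hydrodynamic prediction, in particular
for the Lieb--Liniger gas at every coupling and every density.

\medskip
\noindent{\it Mathematics Subject Classification:} 60F10, 82B10, 81V73, 35Q31.

\section{Introduction}

The ground state of a gas of interacting bosons is a positive function, and
its square is the law of a random configuration of points. Physicists describe
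this point process at large scales by fluid mechanics. In this way Feynman
\cite{Fe} and Reatto and Chester \cite{RC} predicted that small fluctuations
of the density are Gaussian, with a variance fixed by the speed of sound. The
basic observable beyond the Gaussian regime is the \emph{emptiness formation
probability}, namely the probability that a large region contains no particle.

We consider, for $N$ particles on the torus $\T_L=(\R/L\mathbb Z)^d$, the
Hamiltonian
\[
H=-\frac12\sum_{i=1}^N\Delta_{x_i}+\sum_{i<j}v(x_i-x_j)
\]
in one of the two following cases.
\begin{itemize}
\item[(a)] $d\ge1$, and $v\ge0$ is even, bounded, zero outside the unit ball,
and bounded below by a positive constant near the origin.
\item[(b)] $d=1$ and $v=g\delta_0$ with $g>0$. This is the Lieb--Liniger gas
\cite{LL}.
\end{itemize}
Let $E(L,N)$ be the bottom of the spectrum of $H$. We fix a chemical potential
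$\mu>0$ and take for $N=N_L$ any minimizer of $E(L,N)-\mu N$. We denote by
$\Psi$ the normalized ground state and by $\P$ the probability measure
$\Psi^2dx_1\cdots dx_N$. Our object is the density at scale $R$,
\[
\rh=R^{-d}\sum_{i=1}^N\delta_{x_i/R},\qquad x_i\in[-L/2,L/2)^d .
\]
Let $e(\rho)$ be the ground state energy per unit volume at density $\rho$,
and set
\[
p(\lambda)=\sup_{\rho\ge0}\{\lambda\rho-e(\rho)\},\qquad
G(\rho)=e(\rho)-\mu\rho+p(\mu)\ge0 .
\]
We shall assume that there are $\rb>0$ and $C<\infty$ such that
\begin{equation}\tag{H}
C^{-1}(\rho-\rb)^2\le G(\rho)\le C(\rho-\rb)^2\qquad\mbox{for all }\rho\ge0 .
\end{equation}
This means that the speed of sound is positive and finite. It holds for every
$\mu>0$ in case (b), and for almost every $\mu>0$ in case (a) when $v$ is $C^2$
(Lemma \ref{hyp}).

Following his work with Korepin \cite{AK}, Abanov \cite{Ab} predicted that the
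emptiness probability of a one-dimensional quantum fluid is given, at leading
exponential order, by the least action of a flow which opens the hole in
imaginary time. Only the equation of state $e$ should enter. The resulting
equations were studied numerically for the Lieb--Liniger gas by Yeh and Kamenev
\cite{YK}, and solved for polytropic fluids by Yeh, Gangardt and Kamenev
\cite{YGK}. An earlier heuristic approach to the Lieb--Liniger gas is due to
Its, Korepin and Waldron \cite{IKW}.

On the mathematical side, the rate is known when the ground state is an explicit
log-gas, that is for free fermions \cite{Wi} and for the Calogero--Sutherland
model \cite{VV}. For the XXZ chain, integrability leads to an explicit constant
\cite{KMST}. For the XXZ model in dimension $d$, Crawford, Ng and Starr
\cite{CNS} used reflection positivity to prove upper and lower bounds of the
form $e^{-cR^{d+1}}$, with different constants. As far as we know, the
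prediction had not been proved for the Lieb--Liniger gas at finite coupling,
and in case (a) even the exponent $d+1$ had not been established.

Let $\Gamma=(-\infty,0]\times\R^d$ and let $\nu$ be a nonnegative Radon measure
on $\R^d$. A \emph{flow ending at $\nu$} is a couple of locally integrable
functions $\rho:\Gamma\to[0,\infty)$, $m:\Gamma\to\R^d$ such that
\begin{equation}\label{C}
\nu(\phi_0)=\iint_\Gamma(\rho\,\partial_t\phi+m\cdot\nabla\phi)\,dt\,dx
\qquad\mbox{for all }\phi\in C_c^\infty(\Gamma).
\end{equation}
Here $\phi_0=\phi(0,\cdot)$ need not vanish. With the convention $0/0=0$, we put
\[
\Sa(\rho,m)=\iint_\Gamma\Big(\frac{|m|^2}{\rho}+2G(\rho)\Big)dt\,dx,\qquad
\Ia(\nu)=\inf\{\Sa(\rho,m):(\rho,m)\mbox{ ends at }\nu\}.
\]
Our main result is the following.

\begin{theo}\label{main}
Assume {\rm(H)}, and let $R\to\infty$ and $L/R\to\infty$ in an arbitrary way.

1) The law of $\rh$ under $\P$ satisfies a large deviation principle in the
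vague topology, with speed $R^{d+1}$ and good convex rate function $\Ia$.

2) For every nonempty bounded open convex set $D\subset\R^d$,
\[
\lim\frac1{R^{d+1}}\log\P(\mbox{no particle lies in }RD)=-\Ja(D),
\]
where $\Ja(D)=\min\{\Ia(\nu):\nu(D)=0\}$ belongs to $(0,\infty)$.

3) If $e$ is strictly convex, $\Ja(D)$ is achieved at a unique measure $\nu_D$
and by a unique flow. Conditionally on $RD$ being empty, $\rh$ then converges
in probability to $\nu_D$. If $e$ is $C^1$ on $(0,\infty)$, every minimizing
flow solves, in the sense of distributions on $\{t<0\}$,
\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t\rho+\Div m=0,\\
\partial_tm+\Div\big(m\otimes m/\rho\big)-\nabla\Pi(\rho)=0,
\end{array}\right.\qquad \Pi(\rho)=\rho e'(\rho)-e(\rho).
\end{equation}
Both conditions on $e$ hold for the Lieb--Liniger gas.
\end{theo}

Since $L$ may grow arbitrarily fast, one can take the thermodynamic limit
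before letting $R$ go to infinity. Near $\rb$, the rate function reduces to the
quadratic form predicted in \cite{Fe,RC}, see Theorem \ref{rate}.3). We do not
treat hard cores, attractive potentials or lattice models, and we do not obtain
$\Ja(D)$ in closed form.

The starting point of this work is Guionnet's study \cite{Gu} of spherical
integrals, which builds on \cite{GZ} and justifies Matytsin's computation
\cite{Ma}. She splits the action of Dyson's Brownian motion into a kinetic
term, a local function of the density and a boundary term. In the variables
$(\rho,m)$ of Benamou and Brenier \cite{BB}, the first two give the convex
functional $\iint(m^2/\rho+\pi^2\rho^3/3)$, under a linear constraint. From
this she obtains uniqueness, the Euler equation, and a dual problem for a
velocity potential. Up to affine terms, her functional is $\Sa$ for the energy
$e(\rho)=\pi^2\rho^3/6$ of free fermions.

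In \cite{Gu} the local term comes from an identity for the Hilbert transform,
which is special to the log-gas. We use the same splitting at the level of $N$
particles, where the second term is the quantum energy, and we show that this
energy is asymptotically local. Each side of the convex duality then gives one
bound: potentials give the upper bound and flows give the lower bound. No
information on the microscopic structure of $\Psi$ is needed. Section
\ref{secrate} deals with the variational problem and Section \ref{secgas} with
the gas. Two auxiliary lemmas are proved in the appendix.

We shall use the following standard facts, see \cite[Chapter 3]{Ru},
\cite{LSSY} and, in case (b), \cite{LL,KBI}. Let $E_b(n)$ be the lowest energy
of $n$ particles in a cube of side $b$ with Dirichlet boundary conditions. Here
and on the torus, the lowest energy is the same with or without Bose symmetry,
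so that trial functions need not be symmetric. We have
$b^{-d}E_b(n)\to e(\rho)$ when $b\to\infty$ and $nb^{-d}\to\rho$. The function
$e$ is convex and continuous on $[0,\infty)$, it does not depend on the
boundary conditions, and
\begin{equation}\label{growth}
E_b(n)\le C(nb^{-2}+n^2b^{-d}),\qquad e(\rho)\ge C^{-1}\rho^2-C .
\end{equation}
In particular $p$ is finite, convex and nondecreasing. Finally $\Psi$ is
unique, strictly positive and Lipschitz. By uniqueness, $\P$ is translation
invariant. We write $n(A)$ for the number of particles in a set $A$.

\section{Study of the rate function governing the density}\label{secrate}

For $\phi\in C_c^\infty(\Gamma)$ we set
\[
\Lambda(\phi)=\iint_\Gamma\Big[p\Big(\mu+\partial_t\phi+\frac12|\nabla\phi|^2\Big)
-p(\mu)\Big]dt\,dx .
\]
Hypothesis (H) is in force throughout. This section is devoted to the next
theorem, and to an approximation property needed for the lower bound.

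\begin{theo}\label{rate}
1) For every $\nu$,
\begin{equation}\label{dual}
\Ia(\nu)=2\sup_{\phi\in C_c^\infty(\Gamma)}\{\nu(\phi_0)-\Lambda(\phi)\},
\end{equation}
and the infimum defining $\Ia(\nu)$ is achieved when it is finite. The function
$\Ia$ is a good convex rate function which vanishes only at $\rb\,dx$.

2) $\Ja(D)$ is achieved and belongs to $(0,\infty)$. The statements of Theorem
\ref{main}.3) on uniqueness and on the Euler equation hold.

3) Assume that $e$ has a second order Taylor expansion at $\rb$, and put
$c_s^2=\rb e''(\rb)$. For $f\in C_c^\infty(\R^d)$ with zero mean and unitary
Fourier transform $\hat f$,
\[
\lim_{\eps\to0}\eps^{-2}\,\Ia\big((\rb+\eps f)dx\big)
=\frac{c_s}{\rb}\int\frac{|\hat f(k)|^2}{|k|}\,dk .
\]
\end{theo}

\subsection{The dual formula}

The function $h(\alpha,\beta)=p(\mu+\alpha+|\beta|^2/2)-p(\mu)$ is finite and
convex on $\R\times\R^d$. Taking $\alpha+|\beta|^2/2$ and $\beta$ as variables,
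we find its Legendre transform
\[
h^*(\rho,m)=G(\rho)+\frac{|m|^2}{2\rho}\quad(\rho\ge0),\qquad
h^*(\rho,m)=+\infty\quad(\rho<0).
\]
Denote the right hand side of (\ref{dual}) by $2M$. By (\ref{C}) and Young's
inequality, $2M\le\Ia(\nu)$.

Conversely, assume $M<\infty$. On the space $C_c(\Gamma;\R^{1+d})$ consider the
finite convex function $\Theta(\alpha,\beta)=\iint h(\alpha,\beta)$. The linear
form $(\partial_t\phi,\nabla\phi)\mapsto\nu(\phi_0)$, defined on the subspace of
gradients of test functions, is at most $\Theta+M$. By the Hahn--Banach theorem
it extends to a linear form on the whole space which is at most $\Theta+M$. As
$\Theta$ is bounded on bounded sets of functions with a common compact support,
the extension is a Radon measure $(\rho,m)$, and $\Theta^*(\rho,m)\le M$.

Since $h$ is finite everywhere, $\Theta^*$ is infinite on measures which are not
absolutely continuous, and equals $\iint h^*$ on the others \cite{Ro}. Hence
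$(\rho,m)$ is a flow ending at $\nu$ with $\Sa(\rho,m)\le2M$. This proves
(\ref{dual}) and the existence of a minimizer.

By (\ref{dual}), $\Ia$ is convex and lower semicontinuous, and the mass of any
compact set is bounded on its level sets. These are therefore compact. If
$\Ia(\nu)=0$, the minimizer is $(\rb,0)$, so that $\nu=\rb\,dx$.

\subsection{The minimizers}

Choose $w\in C_c^\infty(\R^d;\R^d)$ such that $\Div w\ge-\rb$, with equality on
$D$. Set $\rho=\rb+(1-t^2)\Div w$ and $m=2tw$ for $t\in[-1,0]$, and
$(\rho,m)=(\rb,0)$ for $t<-1$. This flow ends at a measure which vanishes on
$D$. Its action is finite since $\rho\ge t^2\rb$ on $[-1,0]\times\R^d$. The set
$\{\nu(D)=0\}$ is closed and does not contain $\rb\,dx$. Hence $\Ja(D)$ is
achieved and lies in $(0,\infty)$.

The flows ending in $\{\nu(D)=0\}$ form a convex set. If $e$ is strictly
convex, two minimizers thus have the same $\rho$. They have the same $m$ by the
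strict convexity of $|m|^2$, and the same endpoint by (\ref{C}).

Assume now that $e$ is $C^1$, and let $\zeta$ be a smooth vector field with
compact support in $\{t<0\}$. We push a minimizer forward by
$x\mapsto x+\eps\zeta(t,x)$, which does not change its endpoint. With $u=m/\rho$
and $J_\eps=\det(1+\eps\nabla\zeta)$, the new action is
\[
\iint\rho\,|u+\eps(\partial_t\zeta+u\cdot\nabla\zeta)|^2+2G(\rho/J_\eps)J_\eps .
\]
We may differentiate at $\eps=0$, because $|e'(\rho)|\le C(1+\rho)$ and
$\rho\in L^2_{\rm loc}$. Since $G-\rho G'=p(\mu)-\Pi$, we get
\[
\iint m\cdot(\partial_t\zeta+u\cdot\nabla\zeta)-\Pi(\rho)\Div\zeta=0,
\]
which is the second equation in (\ref{euler}). Point 2) is proved.

For point 3), define $f_t$ and $m_t$ by $\hat f_t=e^{c_s|k|t}\hat f$ and
$\hat m_t=ic_sk|k|^{-1}\hat f_t$. These functions are bounded and square
integrable on $\Gamma$, and $(\rb+\eps f_t,\eps m_t)$ is a flow for $\eps$
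small. By (H) and dominated convergence, its action divided by $\eps^2$ tends to
\[
\iint\frac{|m_t|^2}{\rb}+e''(\rb)f_t^2=\frac{c_s}{\rb}\int\frac{|\hat f|^2}{|k|}.
\]
In the other direction, we use $\phi=\eps\varphi$ in (\ref{dual}), with
$p(\mu+a)=p(\mu)+\rb a+a^2/(2e''(\rb))+o(a^2)$. The lower limit of
$\eps^{-2}\Ia$ is then at least
\[
\iint 2f_t\,\partial_t\varphi+2m_t\cdot\nabla\varphi
-\frac{(\partial_t\varphi)^2}{e''(\rb)}-\rb|\nabla\varphi|^2 .
\]
The field $(e''(\rb)f_t,m_t/\rb)$ is a square integrable gradient on $\Gamma$,
hence an $L^2$ limit of gradients of test functions. Along such a sequence the
two bounds agree. \qed

\subsection{Approximation by regular flows}

We call a flow \emph{regular} if it is smooth, $\inf\rho>0$, and
$(\rho-\rb,m)$ has compact support in $\Gamma$. It ends at $\rho_0\,dx$, where
$\rho_0=\rho(0,\cdot)$.

\begin{pr}\label{approx}
If $\Ia(\nu)<\infty$, there are regular flows $(\rho^k,m^k)$ such that
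$\rho^k_0\,dx\to\nu$ and $\limsup_k\Sa(\rho^k,m^k)\le\Ia(\nu)$. If $\nu$
vanishes on a neighbourhood of $\bar D$, they can be chosen so that moreover
\begin{equation}\label{small}
\Big(\int_D\rho^k_0\Big)\Big(1+\int G(\rho^k_0)\Big)\longrightarrow0 .
\end{equation}
\end{pr}

\begin{proof}
Take a minimizer and extend it to $\R^{1+d}$, with $\rho$ even and $m$ odd in
$t$. By (\ref{C}), the field $F=(\rho-\rb,m)$ is divergence free. For
$\zeta\in C_c^\infty(\R^d)$, the function $t\mapsto\rho_t(\zeta)$ has an
absolutely continuous version, with derivative $\int m_t\cdot\nabla\zeta$ and
value $\nu(\zeta)$ at $t=0$.

Let $\kappa_r$ be a radial mollifier at scale $r$, supported in the ball of
radius $r/2$. Define $(\rho^r,m^r)$ by
\[
(\rho^r-\rb,m^r)=(1-r^2)\,F*\kappa_r*\kappa_r .
\]
By convexity and symmetry, $\Sa(\rho^r,m^r)\le\Ia(\nu)$. Moreover
$\rho^r\ge r^2\rb$, and $\rho^r_0\,dx\to\nu$ as $r\to0$.

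Suppose that $\nu$ vanishes near $\bar D$. Pick $\zeta$ equal to one near
$\bar D$ with $\nu(\zeta^2)=0$. By the Cauchy--Schwarz inequality,
\[
\Big|\frac d{dt}\rho_t(\zeta^2)\Big|\le
2\|\nabla\zeta\|_\infty\,\rho_t(\zeta^2)^{1/2}\Big(\int\frac{|m_t|^2}{\rho_t}\Big)^{1/2},
\]
so that $\rho_t(\zeta^2)=o(|t|)$ and $\int_D\rho^r_0=o(r)$. By Jensen's
inequality, $\int G(\rho^r_0)\le Cr^{-1}\iint_{|t|\le r}G(\rho)=o(1/r)$. Hence
(\ref{small}) holds for $\rho^r$ as $r\to0$.

It remains to make the support compact, for a fixed $r$. By (H), $\rho-\rb$ is
in $L^2$, so that $\rho*\kappa_r$ is bounded. As $F*\kappa_r$ has finite action,
it belongs to $L^2(\R^{1+d})$. It is thus the $L^2$ limit of smooth, compactly
supported, divergence free fields $F_j$. (A divergence free $L^2$ field
orthogonal to all of these is a harmonic gradient, and hence vanishes.) The
fields $(1-r^2)F_j*\kappa_r$ converge to $(\rho^r-\rb,m^r)$ in
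$L^2\cap L^\infty$, and their traces on $\{t=0\}$ converge in $L^2(\R^d)$. They
define regular flows for $j$ large. By (H), the action and $\int G(\rho_0)$
pass to the limit. A diagonal argument concludes.
\end{proof}

\section{Application to the Bose gas}\label{secgas}

For a probability density $q$ of a configuration, we denote its Fisher
information by $\mathrm F(q)=4\int|\nabla\sqrt q|^2$ and its energy by
\[
\Ha(q)=\frac18\mathrm F(q)+\E_q\sum_{i<j}v(x_i-x_j).
\]
In case (b) the last term is defined through traces on the diagonals. Both
$\mathrm F$ and $\Ha$ are convex. On $\T_L^N$, the ground state representation
reads
\begin{equation}\label{gs}
\Da(q):=\Ha(q)-E(L,N)=\frac18\int\Big|\nabla\log\frac q{\Psi^2}\Big|^2q .
\end{equation}
Let $\Ent(q)$ be the relative entropy of $q$ with respect to $\P$. The next
lemma is the $N$-particle form of the splitting of the action in \cite{Gu}. It
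is a version of the chain rule used by Otto and Villani \cite{OV}, and we prove
it in Section \ref{appent}.

\begin{lem}\label{chain}
Let $(Z_s)_{s\in[0,s_1]}$ be a random Lipschitz path in $\T_L^N$ with uniformly
bounded speed, and let $q_s$ be the density of $Z_s$. Then
\[
\Ent(q_{s_1})\le\Ent(q_0)+\int_0^{s_1}\big(8\Da(q_s)\,\E|\dot Z_s|^2\big)^{1/2}ds .
\]
The integrand is at most $\E|\dot Z_s|^2+2\Da(q_s)$.
\end{lem}

\subsection{Localization of the energy}

Put $A_b(\lambda)=\sup_n\{\lambda n-E_b(n)\}$. Cubes separated by corridors of
width one do not interact, so that
$e(n(b+1)^{-d})\le(b+1)^{-d}E_b(n)$. Consequently
\begin{equation}\label{Ab}
0\le A_b(\lambda)\le(b+1)^dp(\lambda),\qquad
\lim_{b\to\infty}b^{-d}A_b(\lambda)=p(\lambda).
\end{equation}

We use the many-body form of the IMS localization formula, see \cite{Le}. Let
$(\chi_a)$ be finitely many Lipschitz functions on $\T_L$ with
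$\sum_a\chi_a^2=1$. Given a configuration with density $q$, we give each
particle $x_i$, independently, the label $\sigma_i=a$ with probability
$\chi_a(x_i)^2$. The joint density of positions and labels is $\psi_\sigma^2$,
where $\psi_\sigma=\sqrt q\prod_i\chi_{\sigma_i}(x_i)$. Let $N_a$ be the
expected number of particles with label $a$, and let
\[
\Ha_a=\sum_\sigma\int\Big(\frac12\sum_{i:\sigma_i=a}|\nabla_i\psi_\sigma|^2
+\sum_{i<j:\sigma_i=\sigma_j=a}v(x_i-x_j)\psi_\sigma^2\Big).
\]

\begin{lem}\label{ims}
1) $\sum_a\Ha_a\le\Ha(q)+\frac12\E_q\sum_i\sum_a|\nabla\chi_a(x_i)|^2$.

2) If $\chi_a$ vanishes outside a cube of side $b<L-1$, then
$\Ha_a\ge\lambda N_a-(b+1)^dp(\lambda)$ for all $\lambda$.

3) Let $\Omega=E(L,N_L)-\mu N_L$. Then $\Ha_a-\mu N_a\ge\Omega$. If $\chi_a$
vanishes within distance one of a cube of side $b<L-1$, then
$\Ha_a-\mu N_a\ge\Omega+A_b(\mu)$.
\end{lem}

\begin{proof}
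Since $\sum_a\chi_a\nabla\chi_a=0$, we have
$\sum_\sigma|\nabla_i\psi_\sigma|^2=|\nabla_i\sqrt q|^2+q\sum_a|\nabla\chi_a(x_i)|^2$.
Dropping the interactions between different labels gives 1).

For 2) and 3), fix $\sigma$ and the positions of the particles whose label is
not $a$. In case 2), the remaining function satisfies Dirichlet conditions in
the cube, and we apply (\ref{Ab}). In case 3), we use it as a trial function on
the torus, and recall that $\Omega=\min_{N'}\{E(L,N')-\mu N'\}$. For the last
bound we first multiply it by the Dirichlet ground state which realizes
$A_b(\mu)$ in the empty cube.
\end{proof}

Apply 1) and 2) to a covering of the torus by cubes of bounded size, with
$\lambda$ large. This gives $E(L,N')-\mu N'\ge N'-CL^d$ for every $N'$. Hence
$N_L$ exists and $N_L\le CL^d$.

The following is a local density approximation. Its point is that the error is
$o(R^d)$, however large $L$ is.

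\begin{pr}\label{lda}
Let $\mathcal W$ be a bounded and equicontinuous family of functions supported
in a cube $K\subset\R^d$. Uniformly in $W\in\mathcal W$ and in $q$,
\[
\E_q\sum_iW(x_i/R)-\Da(q)\le R^d\Big(\int[p(\mu+W)-p(\mu)]\,dx+o(1)\Big).
\]
\end{pr}

\begin{proof}
We first bound the number of particles. Let $B_k$ be concentric cubes of side
$b+2k$, with $1\le b\le L/2$ and $0\le k\le L/8$, and put $n_k=\E_qn(B_k)$. We
use two labels, with $\chi_1=1$ on $B_k$ and $\chi_1=0$ outside $B_{k+1}$. Since
$\Da(q)=\Ha(q)-\mu N-\Omega$, Lemma \ref{ims} gives, for $\lambda>0$,
\[
\lambda n_k\le\Da(q)+(b+2k+3)^dp(\mu+\lambda)+C_0\,n_{k+1},
\]
where $C_0$ depends only on $d$. We take $\lambda\ge2C_0$ and iterate up to
$k=\lfloor L/8\rfloor$. As $2^{-k}N$ is then bounded, we obtain
\begin{equation}\label{apriori}
\E_qn(B_0)\le2\lambda^{-1}\Da(q)+C_\lambda b^d .
\end{equation}
With $\lambda$ large, the left hand side in the statement is therefore at most
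$CR^d-\Da(q)/2$. We may thus assume that $\Da(q)\le C'R^d$, and then
$\E_qn(B_0)\le CR^d$ for cubes of side of order $R$.

Fix $\ell$ large and tile $\R^d$ by cubes $Q$ of side $\ell$. Choose functions
$\chi_Q$, supported in the concentric cubes of side $\ell+2\sqrt\ell$, with
$\sum\chi_Q^2=1$ and $\sum|\nabla\chi_Q|^2\le C/\ell$. We keep as labels the
cubes $Q$ within distance $\ell$ of $RK$, and merge the others into one label
$0$. Then $\chi_0$ vanishes on $RK$, and $|\nabla\chi_0|^2\le C/\ell$ by the
Cauchy--Schwarz inequality. All gradients vanish outside a cube of side of order
$R$, so that the error term in Lemma \ref{ims}.1) is at most $CR^d/\ell$.

Let $W_Q$ be the supremum of $W(\cdot/R)$ on the support of $\chi_Q$. We apply
Lemma \ref{ims}.2) to the label $Q$ with $\lambda=\mu+W_Q$, and Lemma
\ref{ims}.3) to the label $0$. This yields
\[
\E_q\sum_iW(x_i/R)-\Da(q)\le\sum_Q(\ell+2\sqrt\ell+1)^dp(\mu+W_Q)
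-R^d|K|p(\mu)+o(R^d)+\frac{CR^d}\ell .
\]
We divide by $R^d$, and let $R$ and then $\ell$ go to infinity.
\end{proof}

\subsection{The upper bound}

We now use exponential weights, in the spirit of Davies' method for heat
kernels \cite{Da}.

\begin{pr}\label{laplace}
For every $\phi\in C_c^\infty(\Gamma)$,
\[
\limsup R^{-d-1}\log\E\exp\big(2R^{d+1}\rh(\phi_0)\big)\le2\Lambda(\phi).
\]
\end{pr}

\begin{proof}
For $t\le0$, let $U_t=R\sum_i\phi(t/R,x_i/R)$, and let $q_t$ be the probability
density proportional to $e^{2U_t}\Psi^2$. By (\ref{gs}),
$\Da(q_t)=\frac12\E_{q_t}|\nabla U_t|^2$. Hence
\[
\frac12\frac d{dt}\log\E e^{2U_t}=\E_{q_t}\partial_tU_t
=\E_{q_t}\sum_i\Big(\partial_t\phi+\frac12|\nabla\phi|^2\Big)\Big(\frac tR,\frac{x_i}R\Big)-\Da(q_t).
\]
We bound the right hand side by Property \ref{lda}. It remains to integrate over
the time interval, of length $O(R)$, outside which $U_t=0$.
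\end{proof}

Property \ref{laplace} bounds the exponential moments of the mass of each
compact set, so that $\rh$ is exponentially tight. The exponential Chebyshev
inequality \cite[Theorem 4.5.3]{DZ} and formula (\ref{dual}) then give the upper
bound in Theorem \ref{main}.1). The upper bound in Theorem \ref{main}.2)
follows, since $\{\nu(D)=0\}$ is closed.

\begin{cor}\label{lln}
For every $k\ge1$,
\[
\lim_{\ell\to\infty}\limsup_{L\to\infty}\E\big|\ell^{-d}n([0,\ell]^d)-\rb\big|^k=0 .
\]
In particular, every moment of the number of particles in a unit cube stays
bounded as $L\to\infty$.
\end{cor}

\begin{proof}
By (H), $p(\mu+a)\le p(\mu)+\rb a+Ca^2$. Hence
$\Lambda(\eps\phi)\le\eps\rb\int\phi_0+C_\phi\eps^2$ for $|\eps|\le1$. By Property
\ref{laplace}, $\rh(f)\to\rb\int f$ in every $L^k$ for $f\in C_c^\infty(\R^d)$,
whenever $R$ and $L/R$ tend to infinity. We take $R=\ell$, and bound the
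indicator function of the unit cube above and below by such functions.
\end{proof}

\subsection{The lower bound}\label{seclow}

\begin{pr}\label{lower}
Let $(\rho,m)$ be a regular flow and $\delta>0$. There are probability densities
$q$ on $\T_L^N$ under which $\rh\to\rho_0\,dx$ in probability, and such that
\[
\limsup R^{-d-1}\Ent(q)\le\Sa(\rho,m)+\delta .
\]
\end{pr}

For an open set $O$ containing $\rho_0\,dx$, the entropy inequality gives
$\log\P(\rh\in O)\ge-(\Ent(q)+\log2)/q(\rh\in O)$. Properties \ref{approx} and
\ref{lower} therefore imply the lower bound in Theorem \ref{main}.1).

\begin{proof}
We construct a random path which starts from $\P$, and apply Lemma \ref{chain}.
Along this path the particles travel in small boxes, each in its ground state,
and are redistributed from time to time.

Fix $\ell$ large and tile $\R^d$ by cubes $Q$ of side $\ell$ and centre $c_Q$.
Let $u=m/\rho$. Choose $T$ such that $u=0$ for $t\le-T$. Choose a cube $B$ of
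side of order $R$, made of cubes $Q$, such that $u(t,x/R)=0$ whenever $x$ is
outside $B$ or within distance $R$ of its boundary. For $t\in[-TR,0]$, let
$\theta_t$ be the flow of the vector field $u(t/R,x/R)$ with
$\theta_{-TR}={\rm id}$. The maps $\theta_t$ and $\theta_t^{-1}$ are Lipschitz
uniformly in $R$, and $\theta_t$ sends $\rb\,dx$ to $\rho(t/R,x/R)\,dx$.

Below, $R$ is large in terms of $\ell$. The constants $C$ may depend on
$(\rho,m)$ and the constants $C_\ell$ also on $\ell$. We write $\eps_\ell$ for
quantities independent of $R$ which vanish as $\ell\to\infty$.

\medskip\noindent
{\it Step 1: the particles to be moved.} Let $X=(x_i)$ have law $\P$. We use two
labels, with $\chi_1=1$ on $B$ and $\chi_1=0$ at distance more than one from
$B$. Let $S$ be the set of particles with label $1$. By translation invariance,
the error term in Lemma \ref{ims}.1) is $O(R^{d-1})$. With Lemma \ref{ims}.2),
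we get
\[
\Ha_0-E(L,N)\le p(\mu)|B|-\mu\E|S|+CR^{d-1}.
\]
The particles outside $S$ will never move. Suppose that the positions $X_S$ are
replaced by new positions $Z_S$ which, given $(X,S)$, have a density $k$
depending only on $(S,X_S)$. Let $q$ be the density of the new configuration.
By convexity, its Fisher information is at most the sum over $S$ of those of the
labelled densities. For each $S$, the information in the fixed variables has not
increased, and the information in the moved variables is at most the average of
$\mathrm F(k)$. Therefore
\begin{equation}\label{surgery}
\Da(q)\le p(\mu)|B|-\mu\E|S|+\frac18\E\,\mathrm F(k)+\Va+CR^{d-1},
\end{equation}
where $\Va$ is the expected interaction of the pairs with at least one member in
$S$.

\medskip\noindent
{\it Step 2: the boxes.} Let $J=\lceil\sqrt R\rceil$, $\tau=TR/J$ and
$t_j=-TR+j\tau$ for $0\le j\le J$. Write $\rho_{j,Q}$ and $u_{j,Q}$ for the
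values of $\rho$ and $u$ at $(t_j/R,c_Q/R)$. Let $n_{j,Q}$ be the number of
$i\in S$ such that $\theta_{t_j}(x_i)\in Q$. By Corollary \ref{lln}, every moment
of $n_{j,Q}$ is bounded uniformly in $R$. Moreover
\begin{equation}\label{count}
\big\|\ell^{-d}n_{j,Q}-\rho_{j,Q}\big\|_{L^2}\le\eps_\ell\qquad(Q\subset B).
\end{equation}
Indeed, $n_{j,Q}=n(\theta_{t_j}^{-1}Q)$ and
$\rb\,|\theta_{t_j}^{-1}Q|=\ell^d(\rho_{j,Q}+o(1))$. We tile space by cubes of
side $\sqrt\ell$ and apply Corollary \ref{lln} to each of them. Those which meet
the boundary of $\theta_{t_j}^{-1}Q$ have total volume at most $C\ell^{d-1/2}$.

We define positions $Y^j=(Y^j_i)_{i\in S}$ as follows. The $n_{j,Q}$ particles
attached to $Q$ are placed in the concentric cube of side $\ell-2$, according to
the square of the Dirichlet ground state. Given $(X,S)$, this is done
independently for different $j$ and $Q$. By (\ref{count}), (\ref{growth}) and
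the convergence of $b^{-d}E_b$,
\begin{equation}\label{cell}
\E\big[E_{\ell-2}(n_{j,Q})-\mu n_{j,Q}\big]+p(\mu)\ell^d
\le\ell^d\big(G(\rho_{j,Q})+\eps_\ell\big)\qquad(Q\subset B).
\end{equation}

\medskip\noindent
{\it Step 3: translations.} For $j<J$ we start from $Y^j$, and translate the
group attached to $Q$ with velocity $u_{j,Q}$ during a time $\tau$. Call
$\tilde Y^j$ the result. The relative displacement of two groups is at most
$C\tau|c_Q-c_{Q'}|/R$, and $\tau/R\to0$. Hence different groups stay at distance
more than one, and do not interact. Since $\tau^2/R\le C$,
\begin{equation}\label{close}
|Y^j_i-\theta_{t_j}(x_i)|+|\tilde Y^j_i-\theta_{t_{j+1}}(x_i)|\le C\ell .
\end{equation}

Only $O(R^{d-1})$ groups, all close to $\partial B$, are attached to a cube
outside $B$ or can interact with a fixed particle. In case (a), each pair formed
by a member of such a group and a fixed particle contributes at most
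$\|v\|_\infty$. In case (b), it contributes at most $g$ times the supremum of the
one-particle marginal of the group, and this supremum is at most
$(8E_{\ell-2}(n_{j,Q}))^{1/2}$. By the moment bounds, all these boundary terms
add up to at most $C_\ell R^{d-1}$. Thus (\ref{surgery}) and (\ref{cell}) show
that, throughout the $j$-th translation,
\[
\E|\dot Z|^2+2\Da(q)\le\sum_{Q\subset B}\ell^d
\big(\rho_{j,Q}|u_{j,Q}|^2+2G(\rho_{j,Q})+\eps_\ell\big)+C_\ell R^{d-1}.
\]
Multiplying by $\tau$ and summing over $j$, we recognize a Riemann sum. By Lemma
\ref{chain}, the translations increase the entropy by at most
$R^{d+1}(\Sa(\rho,m)+\eps_\ell+o(1))$.

\medskip\noindent
{\it Step 4: junctions.} Let $\xi^j_i$ be independent vectors, with a smooth
density supported in the unit ball and of finite Fisher information. Put
$\tilde Y^{-1}=X_S+\xi^{-1}$. For $0\le j\le J$, we join $\tilde Y^{j-1}$ to $Y^j$
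by the bridge
\[
Z_s=(1-s)\tilde Y^{j-1}+sY^j+s(1-s)\xi^j,\qquad0\le s\le1 .
\]
By (\ref{close}), $\E|\dot Z_s|^2\le C_\ell R^d$. Given $(X,S)$, the three terms
are independent. The conditional Fisher information of $Z_s$ is thus at most
four times the larger of those of $\tilde Y^{j-1}$ and $Y^j$. By (\ref{growth}),
its expectation is at most $C_\ell R^d$.

Every particle $i$, moved or not, stays within distance $C\ell$ of
$\theta_{t_j}(x_i)$. Hence $i$ and $i'$ can only interact if
$|x_i-x_{i'}|\le C\ell$, and the expected number of such pairs with $i\in S$ is
at most $C_\ell R^d$. Each of them contributes at most $\|v\|_\infty$ in case
(a). In case (b) it contributes at most $C/(s(1-s))$, as we see by integrating
over $\xi^j_i$. By (\ref{surgery}),
\[
\Da(q_s)\le\frac{C_\ell R^d}{s(1-s)} .
\]
The square root of this bound is integrable. By Lemma \ref{chain}, each bridge
increases the entropy by at most $C_\ell R^d$.

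We finally join $X_S$ to $\tilde Y^{-1}$ by $Z_s=X_S+s\xi^{-1}$. Convolution does
not increase the Fisher information of the labelled densities. Bounding the
interaction as above, we get $\Da(q_s)\le CR^d/s$, and this piece costs at most
$CR^d$. Altogether the junctions cost at most $C_\ell JR^d=o(R^{d+1})$.

\medskip\noindent
{\it Step 5: conclusion.} Let $q$ be the density of the final configuration, in
which the particles of $S$ are at $Y^J$. We have shown that
$\limsup R^{-d-1}\Ent(q)\le\Sa(\rho,m)+\eps_\ell$. Each particle is within
distance $C\ell$ of $\theta_0(x_i)$, and the empirical density of $X$ converges
to $\rb\,dx$. Hence $\rh\to\rho_0\,dx$ under $q$. It remains to choose $\ell$
large.
\end{proof}

\subsection{The emptiness formation probability}

We prove the lower bound in Theorem \ref{main}.2). By translation invariance we
may assume that $0\in D$. Given a regular flow, we add one piece to the path of
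Section \ref{seclow} in order to remove the last particles from $RD$.

Call a cube $Q$ \emph{marked} if it meets $RD$. In the definition of $Y^J$, we
now place the particles attached to a marked cube independently, with density
$\ell^{-d}\gamma((x-c_Q)/\ell)$. Here $\gamma$ is a fixed smooth density of
finite Fisher information, supported in $(-1/2,1/2)^d$. The estimates of Step 4
remain valid. Then, in unit time, we translate all these particles by one vector
of length $({\rm diam}\,D+1)R$. After this, $RD$ is empty.

The region swept by this translation lies well inside $RK$, for a cube $K$
depending only on $D$. We choose $B$ so that it contains $RK$. In the rest of the
proof, $C$ does not depend on the flow, and $\ell$ is large in terms of the flow.
By (\ref{count}), along the last piece,
\[
\E|\dot Z|^2\le CR^{d+2}\Big(\int_D\rho_0+\eps_\ell\Big).
\]
Each translated particle has Fisher information at most $C$. Given all the other
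particles, it has a density at most $C\ell^{-d}$. Each marked group meets a
bounded number of other groups at any given time, and conversely. The expected
energy involving translated particles is therefore at most
\[
C\sum_{Q\subset RK}\E\big[n_{J,Q}+\ell^{-d}n_{J,Q}^2\big]
\le CR^d\Big(1+\int_K\rho_0^2\Big)\le CR^d\Big(1+\int G(\rho_0)\Big),
\]
by (\ref{count}) and (H). The other groups are bounded as in Step 3. Thus
(\ref{surgery}) and (\ref{cell}) give $\Da(q_s)\le CR^d(1+\int G(\rho_0))$.

The final density $q$ is carried by the event that $RD$ is empty, so this event
has probability at least $e^{-\Ent(q)}$. We apply Lemma \ref{chain}, and let $R$
and then $\ell$ go to infinity, to obtain
\[
\liminf\frac{\log\P(n(RD)=0)}{R^{d+1}}\ge-\Sa(\rho,m)
-C\Big(\int_D\rho_0\Big)^{1/2}\Big(1+\int G(\rho_0)\Big)^{1/2}.
\]

Now dilate a minimizer for $\Ja(D)$ by a factor $\lambda>1$, in both space and
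time. Its action becomes $\lambda^{d+1}\Ja(D)$, and its endpoint vanishes on the
neighbourhood $\lambda D$ of $\bar D$. By Property \ref{approx} and
(\ref{small}), the above lower limit is at least $-\lambda^{d+1}\Ja(D)$. Letting
$\lambda\downarrow1$ proves Theorem \ref{main}.2).

Finally, assume that $\nu_D$ is unique and let $O$ be an open neighbourhood of
it. On the closed set $\{\nu(D)=0\}\setminus O$, the infimum of the good rate
function $\Ia$ is strictly larger than $\Ja(D)$. Points 1) and 2) of Theorem
\ref{main} then give the conditional convergence. With Theorem \ref{rate}.2) and
Lemma \ref{hyp}, the proof of Theorem \ref{main} is complete. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{chain}}\label{appent}

We may assume that the right hand side is finite. Let $k_\eps$ be the heat
kernel on $\T_L^N$, and set
\[
q^\eps_s=\E\,k_\eps(\cdot-Z_s),\qquad j^\eps_s=\E\,[\dot Z_s\,k_\eps(\cdot-Z_s)].
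\]
Then $q^\eps_s$ is smooth and positive, $\partial_sq^\eps+\Div j^\eps=0$, and
$\int|j^\eps_s|^2/q^\eps_s\le\E|\dot Z_s|^2$. The function $U=-\log\Psi^2$ is
Lipschitz. Hence, by (\ref{gs}),
\[
\frac d{ds}\Ent(q^\eps_s)=\int j^\eps_s\cdot(\nabla\log q^\eps_s+\nabla U)
\le\big(8\Da(q^\eps_s)\,\E|\dot Z_s|^2\big)^{1/2}.
\]
We have
\[
8\Da(q^\eps_s)=\mathrm F(q^\eps_s)+2\int\nabla q^\eps_s\cdot\nabla U+\int|\nabla U|^2q^\eps_s .
\]
If $\Da(q_s)<\infty$, then $\mathrm F(q^\eps_s)\le\mathrm F(q_s)<\infty$ and
$q^\eps_s\to q_s$ in $W^{1,1}$. Therefore
$\limsup_{\eps\to0}\Da(q^\eps_s)\le\Da(q_s)$. Moreover
$8\Da(q^\eps_s)\le2\mathrm F(q_s)+2\|\nabla U\|_\infty^2$ and
$\mathrm F(q_s)\le8\Da(q_s)+8E(L,N)$, which gives an integrable bound independent
of $\eps$.

Convolution does not increase $\int q\log q$ and $U$ is continuous, so that
$\limsup\Ent(q^\eps_0)\le\Ent(q_0)$. The entropy is also lower semicontinuous. We
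integrate in $s$ and let $\eps\to0$. \qed

\subsection{On the equation of state}

\begin{lem}\label{hyp}
In case {\rm(b)}, $e$ is smooth and strictly convex on $(0,\infty)$, and {\rm(H)}
holds for every $\mu>0$. In case {\rm(a)} with $v$ of class $C^2$, $e$ is $C^1$
on $(0,\infty)$, and {\rm(H)} holds for Lebesgue almost every $\mu>0$.
\end{lem}

\begin{proof}
By convexity and (\ref{growth}), it is enough to check (H) near $\rb$. Also
$e(\rho)\le C\rho^2$, so that $p(\mu)>0=p(0)$ and $G$ vanishes only at positive
densities. In case (b), the Bethe ansatz solution shows that $e$ is smooth on
$(0,\infty)$ with $e''>0$, see \cite{LL} and \cite[Chapter I]{KBI}. This gives
the first claim.

In case (a), take the Dirichlet ground state of $n$ particles in a cube of side
$b$, with $nb^{-d}\to\rho>0$, and dilate it by a factor $\lambda$ close to one.
Its energy becomes $\lambda^{-2}E_{\rm kin}+\E\sum_{i<j}v(\lambda(x_i-x_j))$,
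where $E_{\rm kin}$ is the initial kinetic energy. Since $v$ is bounded below
near the origin, the number of pairs at distance at most two is bounded by
$C(n+\sum_{i<j}v(x_i-x_j))$. The first two derivatives of the energy in
$\lambda$ are thus $O(b^d)$. Letting $b\to\infty$ along a subsequence, we find a
real number $a$ such that
\[
\lambda^de(\lambda^{-d}\rho)\le e(\rho)+a(\lambda-1)+C(\lambda-1)^2 .
\]
Hence $e(\rho+s)\le e(\rho)+a's+Cs^2$ for some $a'$ and all small $s$. Being
convex, $e$ is differentiable at $\rho$ with $e'(\rho)=a'$. This shows that $e$
is $C^1$, and gives the upper bound in (H).

The convex function $p$ has a second order expansion at almost every $\mu$. At
such a point, with $\rb=p'(\mu)$, we have $p(\mu+s)\le p(\mu)+\rb s+Cs^2$ for
small $s$. Taking Legendre transforms gives the lower bound in (H) near $\rb$.
\end{proof}

\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{99}
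\bibitem{Ab} A.~G. Abanov, Hydrodynamics of correlated systems, in
{\it Applications of Random Matrices in Physics}, Springer, 2006.
\bibitem{AK} A.~G. Abanov, V.~E. Korepin, On the probability of ferromagnetic
strings in antiferromagnetic spin chains, {\it Nucl. Phys. B} 647 (2002).
\bibitem{BB} J.-D. Benamou, Y. Brenier, A computational fluid mechanics solution
to the Monge--Kantorovich mass transfer problem, {\it Numer. Math.} 84 (2000).
\bibitem{CNS} N. Crawford, S. Ng, S. Starr, Emptiness formation probability,
{\it Comm. Math. Phys.} 345 (2016).
\bibitem{Da} E.~B. Davies, Explicit constants for Gaussian upper bounds on heat
kernels, {\it Amer. J. Math.} 109 (1987).
\bibitem{DZ} A. Dembo, O. Zeitouni, {\it Large Deviations Techniques and
Applications}, second edition, Springer, 1998.
\bibitem{Fe} R.~P. Feynman, Atomic theory of the two-fluid model of liquid
helium, {\it Phys. Rev.} 94 (1954).
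\bibitem{Gu} A. Guionnet, First order asymptotics of matrix integrals; a rigorous
approach towards the understanding of matrix models, {\it Comm. Math. Phys.} 244
(2004).
\bibitem{GZ} A. Guionnet, O. Zeitouni, Large deviations asymptotics for spherical
integrals, {\it J. Funct. Anal.} 188 (2002).
\bibitem{IKW} A.~R. Its, V.~E. Korepin, A.~K. Waldron, Probability of phase
separation for the Bose gas with delta interaction, preprint, 1995.
\bibitem{KMST} N. Kitanine, J.-M. Maillet, N.~A. Slavnov, V. Terras, Large
distance asymptotic behaviour of the emptiness formation probability of the XXZ
spin-1/2 Heisenberg chain, {\it J. Phys. A} 35 (2002).
\bibitem{KBI} V.~E. Korepin, N.~M. Bogoliubov, A.~G. Izergin, {\it Quantum Inverse
Scattering Method and Correlation Functions}, Cambridge Univ. Press, 1993.
\bibitem{Le} M. Lewin, Geometric methods for nonlinear many-body quantum systems,
{\it J. Funct. Anal.} 260 (2011).
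\bibitem{LL} E.~H. Lieb, W. Liniger, Exact analysis of an interacting Bose gas I,
{\it Phys. Rev.} 130 (1963).
\bibitem{LSSY} E.~H. Lieb, R. Seiringer, J.~P. Solovej, J. Yngvason, {\it The
Mathematics of the Bose Gas and its Condensation}, Birkh\"auser, 2005.
\bibitem{Ma} A. Matytsin, On the large-$N$ limit of the Itzykson--Zuber integral,
{\it Nucl. Phys. B} 411 (1994).
\bibitem{OV} F. Otto, C. Villani, Generalization of an inequality by Talagrand and
links with the logarithmic Sobolev inequality, {\it J. Funct. Anal.} 173 (2000).
\bibitem{RC} L. Reatto, G.~V. Chester, Phonons and the properties of a Bose
system, {\it Phys. Rev.} 155 (1967).
\bibitem{Ro} R.~T. Rockafellar, Integrals which are convex functionals II,
{\it Pacific J. Math.} 39 (1971).
\bibitem{Ru} D. Ruelle, {\it Statistical Mechanics: Rigorous Results}, Benjamin,
1969.
\bibitem{VV} B. Valk\'o, B. Vir\'ag, Large gaps between random eigenvalues,
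{\it Ann. Probab.} 38 (2010).
\bibitem{Wi} H. Widom, The strong Szeg\H{o} limit theorem for circular arcs,
{\it Indiana Univ. Math. J.} 21 (1971).
\bibitem{YGK} H.-C. Yeh, D.~M. Gangardt, A. Kamenev, Emptiness formation in
polytropic quantum liquids, {\it J. Phys. A} 55 (2022).
\bibitem{YK} H.-C. Yeh, A. Kamenev, Emptiness formation probability in
one-dimensional Bose liquids, {\it Phys. Rev. A} 101 (2020).
\end{thebibliography}

\end{document}
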